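\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\area}{\operatorname{Area}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Complete surfaces of negative curvature\\[2mm] in $\Hy^2\times\R$ and $\Sp^2\times\R$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, if $M^2$ has bounded Gaussian curvature, no complete surface in $M^2\times\R$ has extrinsic curvature bounded above by a negative constant. Hence the Gaussian curvature $K$ of a complete surface satisfies $\sup K\geq0$ in $\Sp^2\times\R$ and $\sup K\geq-1$ in $\Hy^2\times\R$. Both bounds are sharp, and nothing is assumed on the derivatives of $K$. We then classify the complete surfaces of constant curvature in $\Sp^2\times\R$. The method also gives Efimov's theorem in $\Sp^3$ and $\Hy^3$.
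\end{abstract}

\section{Introduction.}

Hilbert proved that the hyperbolic plane admits no isometric immersion into $\R^3$. Efimov \cite{Ef,KM} proved the same for every complete surface whose Gaussian curvature $K$ is bounded above by a negative constant. Hilbert's argument carries over to $\Sp^3$ and $\Hy^3$, but Efimov's depends on the Euclidean structure. Its counterpart in those two spaces was obtained by Schlenker \cite{S1} under a hypothesis on the gradient of $K$, and the unrestricted statement is listed as open in \cite{GMT}.

In $\Hy^2\times\R$ and $\Sp^2\times\R$, Aledo, Espinar and G\'alvez \cite{AEG} excluded complete surfaces of \emph{constant} curvature $K<-1$. They asked about the range $-1\leq K<0$ in $\Sp^2\times\R$; see also \cite{EGR}. The strongest earlier result that we know comes from a preprint of Schlenker on 3-manifolds of pinched curvature \cite{S2}. Provided that $\|\nabla |K|^{-1/2}\|$ is bounded, it excludes $\sup K<-1/4$ in $\Sp^2\times\R$ and $\sup K<-(2+\sqrt5)/4$ in $\Hy^2\times\R$. So even the constants $-1/4\leq K<0$ were left undecided in $\Sp^2\times\R$. Compact surfaces were treated by Torralbo and Urbano \cite{TU}, and graphs by G\'alvez and Teruel \cite{GT}.

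Our main result removes both the gap in the constants and the gradient hypothesis: {\it if $M^2$ has bounded Gaussian curvature, then $M^2\times\R$ contains no complete immersed surface with extrinsic curvature bounded above by a negative constant.}

The general plan is Efimov's: show that the third fundamental form is convex, and deduce that the area is finite. As in \cite{S2}, convexity refers to a connection with torsion, which we introduce in Section 2. In Section 3 we estimate distances in a disc whose boundary arcs follow two nearly parallel vector fields. In Section 4 this estimate yields convexity, with no derivative of the curvature involved.

Section 5 contains the main theorem. There a first integral of the geodesics replaces the pinching condition of \cite{S2}. We also treat $\Sp^3$, $\Hy^3$ and the homogeneous spaces $\mathbb E(\kappa,\tau)$. Finally, in Section 6 we show that the complete surfaces of constant curvature in $\Sp^2\times\R$ are the rotational spheres of \cite{AEG}, the slices and the vertical cylinders.

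\section{Preliminaries.}

Surfaces are connected, and metrics and immersions are of class $C^\infty$. Passing to the universal cover, we always take the immersed surface $\Sigma$ to be simply connected and oriented. We write $I=\la\,,\ra$ for its metric, $\nabla$ for the Levi-Civita connection, $d$ for the distance, $dA$ for the area element and $J$ for the rotation by $\pi/2$. For a field of endomorphisms $B$ we put $d^\nabla B(X,Y)=(\nabla_XB)Y-(\nabla_YB)X$.

Let $\Sigma$ be immersed in $M^2\times\R$, with unit normal $N$, shape operator $S$ and height function $h$. Its extrinsic curvature is $\det S$. Decompose the unit vertical field as $T+\nu N$, where $T=\nabla h$. If $K_M$ is the curvature of $M^2$, the Gauss and Codazzi equations are
\begin{equation}\label{GC}
K=\det S+K_M\nu^2,\qquad d^\nabla S(X,Y)=K_M\,\nu\,(\la Y,T\ra X-\la X,T\ra Y).
\end{equation}
The vertical field is parallel, so $B=S$ satisfies
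\begin{equation}\label{T}
|T|^2+\nu^2=1,\qquad \nabla_XT=\nu BX,\qquad d\nu(X)=-\la BX,T\ra .
\end{equation}

We call a pair $(I,B)$ on $\Sigma$ {\it admissible} if $I$ is complete and there are constants $c,C_0>0$ such that
$$
\det B\leq-c,\qquad |K-\det B|+|d^\nabla B|+|B-B^t|\leq C_0 .
$$
Its {\it third fundamental form} is the metric $I\!I\!I=\la B\cdot,B\cdot\ra$, with area element $dA_*=|\det B|\,dA$. The letter $C$ denotes positive constants, which depend only on $c$ and $C_0$ unless we say otherwise. An admissible pair satisfies
\begin{equation}\label{areas}
K\leq C_0,\qquad (1+|K|+|d^\nabla B|)\,dA\leq C\,dA_* .
\end{equation}

A {\it $B$-geodesic} is a curve $\gamma$ whose {\it direction} $E=B\gamma'$ is a parallel unit field. These are the $I\!I\!I$-unit geodesics of the connection $B^{-1}\nabla B$ of \cite{S2}. For $w$ in the unit tangent bundle $U\Sigma$, let $\gamma_w$ be the $B$-geodesic with initial direction $w$, and let $[0,L(w))$ be its maximal forward interval. The function $L:U\Sigma\to(0,\infty]$ is lower semicontinuous. If $L(w)<\infty$, then $\gamma_w$ leaves every compact set. We put $\exp_o(tw)=\gamma_w(t)$ for $w\in U_o\Sigma$ and $0\le t<L(w)$.

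In the next two lemmas $(I,B)$ is admissible.

\begin{lemma}\label{jacobi}
Let $F(t,s)$ be a family of $B$-geodesics, and write
$$
BF_t=E,\qquad BF_s=aE+bJE,\qquad \nabla_sE=gJE .
$$
Then $|a_t|+|b_t-g|+|g_t|\leq C|b|$. In particular, $\exp_o$ maps bounded subsets of its domain into sets of finite area.
\end{lemma}
\begin{proof}
We have $d^\nabla B(F_t,F_s)=a_tE+(b_t-g)JE$. Also, $g_tJE=\nabla_t\nabla_sE-\nabla_s\nabla_tE$ has norm $|K\,dA(F_t,F_s)|$. Since $|dA_*(F_t,F_s)|=|b|$, the inequality follows from (\ref{areas}). Gronwall's lemma gives the last assertion.
\end{proof}

\begin{lemma}\label{cone}
For every unit vector $E$ and every real $b\neq0$ there is a vector $Z$ with $\la BZ,JE\ra=b$ and $|\la Z,E\ra|<C|b|$.
\end{lemma}
\begin{proof}
If $B^tJE$ and $E$ are independent, we can even take $\la Z,E\ra=0$. Otherwise $B^tJE=\mu E$. Then $\mu'=\la B^tE,JE\ra$ satisfies $\mu\mu'=-\det B\geq c$ and $|\mu-\mu'|\leq C_0$. Hence $|\mu|$ is bounded away from zero, and $Z=(b/\mu)E$ works.
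\end{proof}

\section{A distance estimate for discs.}

Let $D$ be a compact flat disc with smooth boundary. It has a developing map $\Phi:D\to\R^2$, not necessarily injective, which identifies its tangent planes with $\R^2$. For a unit vector $e\in\R^2$ let
$$
d_e(P,Q)=\inf_\sigma\int|\la\sigma',e\ra|,
$$
where $\sigma$ ranges over the Lipschitz paths in $D$ from $P$ to $Q$. The following fact is known for polygons; see \cite{HS}.

\begin{lemma}\label{taut}
A shortest path $\Gamma$ from $P$ to $Q$ in $D$ realizes $d_e(P,Q)$ for every $e$. Consequently, if $\ell$ is its length,
\begin{equation}\label{de}
|d_e(P,Q)-d_{e'}(P,Q)|\leq\ell\,|e-e'|,\qquad
\ell\,|\la Je,e'\ra|\leq d_e(P,Q)+d_{e'}(P,Q).
\end{equation}
\end{lemma}
\begin{proof}
Put $x=\la\Phi,e\ra$. For every path, $\int|\la\sigma',e\ra|=\int n_\sigma(y)\,dy$, where $n_\sigma(y)$ counts the solutions of $x\circ\sigma=y$. Almost every $y$ is a regular value of $x|_{\partial D}$, differs from $x(P)$, $x(Q)$ and the local extreme values of $x\circ\Gamma$, and has $n_\Gamma(y)<\infty$.

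For such $y$, the set $\{x=y\}$ is a finite union of disjoint straight chords, each of which separates $D$. Applying $\Phi$ shows that a chord is the only shortest path between any two of its points. Since $n_\Gamma(y)<\infty$, the path $\Gamma$ meets each chord at most once, and it crosses the chord when it does. So $n_\Gamma(y)$ of the chords separate $P$ from $Q$, and $n_\sigma(y)\geq n_\Gamma(y)$ for every competitor $\sigma$.

The inequalities (\ref{de}) follow by integrating their pointwise versions along $\Gamma$.
\end{proof}

\begin{lemma}\label{bigon}
Let $D$ be a closed disc in a Riemannian surface with $K\leq C_0$, bounded by two piecewise regular arcs $\sigma_+,\sigma_-$ from $P$ to $Q$. Let $E_\pm$ be continuous, piecewise smooth unit fields along $\sigma_\pm$. Put $k=|\la JE_+,E_-\ra|(P)$ and
$$
m=\sum_\pm\int|\la\sigma_\pm',E_\pm\ra|,\qquad
\theta=\sum_\pm\int|\nabla_{\sigma'_\pm}E_\pm|,\qquad
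\eta=\theta+\int_D(1+|K|)\,dA .
$$
If $\eta<k/4$, then $d(P,Q)\leq C(m+\eta)/k$.
\end{lemma}
\begin{proof}
Rounding the corners changes all these quantities arbitrarily little, so we assume that $\partial D$ is smooth. We measure distances inside $D$.

Suppose first that $D$ is flat, and let $\ell=d(P,Q)$. We claim that
\begin{equation}\label{flat}
k\,\ell\leq m+2\area(D)+(2\ell+3)\,\theta .
\end{equation}
Take a smooth $f$ with $|f-d(P,\cdot)|\leq1/2$ and $|\nabla f|\leq2$. By the coarea formula there is a regular value $r\in(\ell+1,\ell+2)$ of $f$ and $f|_{\partial D}$ whose level set has length at most $2\area(D)$. The component $D_0$ of $\{f\leq r\}$ which contains $P$ also contains $Q$. Each component of $\partial D\setminus D_0$ is an arc whose ends are joined by an arc of $\{f=r\}$, and different components give different level arcs.

Replace those parts of $\sigma_\pm$ by the level arcs, keeping the parameter intervals and the functions $E_\pm(t)\in\R^2$. The new paths lie in $\{d(P,\cdot)\leq\ell+3\}$, and $m$ has increased by at most $2\area(D)$. Along either new path $\sigma$, the function $\varphi(t)=d_{E(t)}(P,\sigma(t))$ satisfies
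$$|\varphi'|\leq|\la\sigma',E\ra|+(\ell+3)|E'|$$
almost everywhere, by (\ref{de}). Integrate this, and use (\ref{de}) once more to return from the final value of $E$ to the initial one. We get
$$
d_{E(0)}(P,Q)\leq\int|\la\sigma',E\ra|+(2\ell+3)\int|E'| .
$$
Adding the two estimates and using the second inequality in (\ref{de}) proves (\ref{flat}).

In general, solve $\Delta u=K$ in $D$ with $u=0$ on $\partial D$. The metric $e^{2u}I$ is flat and has the same $m$ and $k$. Along $\partial D$ its connection form differs from that of $I$ by the normal derivative of $u$. Splitting $K$ into its positive and negative parts, the maximum principle gives $\int_{\partial D}|\partial_nu|\leq\int_D|K|\,dA$. So $\theta$ increases by at most this amount.

The Fiala--Huber inequality \cite{Hu} states that a disc $\Omega$ satisfies
$$|\partial\Omega|^2\geq\Big(4\pi-2\int_\Omega K^+dA\Big)\area(\Omega).$$
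Filling holes and adding over components, we get $|\partial\Omega|^2\geq2\pi\area(\Omega)$ for every smooth subdomain of $D$. Let $A_\pm(t)=\area\{\pm u>t\}$ for $t>0$. By the coarea formula, the Cauchy--Schwarz inequality and the divergence theorem,
$$
2\pi A_+\leq-\eta A_+',\qquad 2\pi A_-\leq-C_0A_-A_-'
$$
for almost every $t$. The first inequality gives $A_+(t)\leq\area(D)e^{-2\pi t/\eta}$, and hence $\int_De^{2u}dA\leq2\area(D)$. The second gives $u\geq-C_0\area(D)/2\pi\geq-C_0$.

Thus the flat distance $\ell$ from $P$ to $Q$ satisfies $k\ell\leq m+4\eta+2\eta\ell$, by (\ref{flat}). Therefore $d(P,Q)\leq e^{C_0}\ell\leq2e^{C_0}(m+4\eta)/k$.
\end{proof}

\section{Convexity of the third fundamental form.}

Throughout this section $(I,B)$ is admissible. For an open subset of the Euclidean plane, convexity makes the exit time of a ray depend continuously on the ray. We prove the same property for $L$.

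Let $\xi_1,\xi_2,\xi_3$ be the following frame on $U\Sigma$. The trajectories $(\gamma,E)$ of $\xi_1$ and $\xi_2$ have $E$ parallel, with $B\gamma'=E$ and $B\gamma'=JE$ respectively. The field $\xi_3$ rotates the fibres at unit speed.

\begin{proposition}\label{main}
There is $\ell_0>0$ with the following property. Let $0<\ell\leq\ell_0$, $0<r\leq\ell^2$ and $|\lambda|\leq1$, and let $w(s)$, $|s|\leq r$, be a trajectory of $\xi_2+\lambda\xi_3$. If $L(w(0))>\ell$, then $L(w(s))>\ell/2$ for $|s|\leq r/8$.
\end{proposition}
\begin{proof}
Up to reversing the orientation, it suffices to consider $s\geq0$. The set
$$
O=\{(t,s)\in[0,\ell]\times[0,r]:\ t<L(w(s))\}
$$
is open in the rectangle. It contains a compact neighbourhood $\mathcal K$ of the two sides $t=0$ and $s=0$.

Apply Lemma \ref{jacobi} to $F(t,s)=\gamma_{w(s)}(t)$, and put $E_0=BF_t$. At $t=0$ we have $(a,b,g)=(0,1,\lambda)$. So, if $\ell_0\leq1/100$ is small,
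$$
|a|\leq1/100,\qquad|b-1|\leq1/100,\qquad|g|\leq2,\qquad|g_t|\leq C\qquad\mbox{on }O.
$$
Thus $F$ is a local diffeomorphism, and we pull everything back to $O$. There $I\!I\!I$ is uniformly equivalent to $dt^2+ds^2$. By $d$ we still mean the distance between the images in $\Sigma$. A curve with $B\gamma'=\cos\psi\,E_0+\sin\psi\,JE_0$ satisfies
\begin{equation}\label{slope}
t'+as'=\cos\psi,\qquad bs'=\sin\psi .
\end{equation}

\noindent\textbf{1.} {\it A foliation by convex arcs.} Put $\ep=r/(8\ell^2)$ and
$$
\psi_0(t)=\ep(t-10\ell),\qquad E_1=\cos\psi_0\,E_0+\sin\psi_0\,JE_0 .
$$
The connection form of $E_1$ is $\varpi=\la\nabla E_1,JE_1\ra=g\,ds+\ep\,dt$. Let $\Gamma_v$ be the trajectory of $B^{-1}E_1$ from $(0,v)$, for $0<v\leq7\ep\ell^2$. By (\ref{slope}) it is a graph with slope in $[-11\ep\ell,-8\ep\ell]$. So it reaches $s=0$ with $t\leq7\ell/8$, unless it leaves $O$ first.

Let $v_*>0$ be the supremum of those $v$ such that every $\Gamma_{v'}$ with $v'\leq v$ reaches $s=0$ inside $O$. For $v<v_*$, the compact region $\Omega_v$ under $\Gamma_v$ lies in $O$. If $v_*=7\ep\ell^2$, then $\Omega=\bigcup_{v<v_*}\Omega_v$ contains $\{\ell/2\}\times[0,\ep\ell^2]$, which is the assertion.

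Since $I$ is complete, there is a smooth proper function $\rho\geq0$ on $\Sigma$ with $|\nabla\rho|\leq1$. {\it It suffices to show that $\rho$ is bounded on $\Omega$.} Indeed, if $\Omega$ contains $(t,s)$ it contains $[0,t]\times\{s\}$, and all these $B$-geodesic segments would then lie in one compact subset of $\Sigma$. Their limits would exist, so that $\overline\Omega\subset O$. Then $\Gamma_{v_*}$ and its neighbours would reach $s=0$ in $O$, forcing $v_*=7\ep\ell^2$.

Regard $v$ as a function on $\Omega$. The form $\zeta=\la B\cdot,JE_1\ra$ vanishes on the arcs, so $\zeta=\mu\,dv$, with $\mu=\cos\psi_0(0)$ on $t=0$. Moreover
$$
d\log\mu\wedge\zeta=d\zeta=\la d^\nabla B,JE_1\ra-\varpi\wedge\la B\cdot,E_1\ra
$$
is bounded by $C\,dA_*$. Hence $\log\mu$ has derivative at most $C$ in modulus along the arcs. Decreasing $\ell_0$, we obtain
\begin{equation}\label{layer}
1/2\leq\mu\leq2,\qquad1/3\leq\partial_sv\leq3,\qquad\int_{\{v\geq v_*-V\}}dA_*\leq CV .
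\end{equation}

From now on $C$ may also depend on $\ep$ and $\ell$, but not on the number $V$ or the point $P$ below. Let $M(V)$ be the maximum of $\rho$ on $\mathcal K\cup\Omega_{v_*-V}$. We will prove that
\begin{equation}\label{dyadic}
M(V/2)\leq M(V)+CV^{1/4}
\end{equation}
for all small $V>0$. Summing over $V,V/2,V/4,\dots$ then bounds $\rho$ on $\Omega$.

So let $P=(t_P,s_P)\in\Omega_{v_*-V/2}$ satisfy $\rho(P)>M(V)+V^{1/4}$. In particular $P\notin\mathcal K$ and $v(P)>v_*-V$. Write $\Omega'=\Omega_{v_*-V/4}$.

\medskip\noindent\textbf{2.} {\it Two families of $B$-geodesics.} Put $\delta=\sqrt{\ep V}/4$. For $0\leq q\leq6V$, let $\gamma^\pm_q$ be the $B$-geodesic whose direction at $\gamma_q^\pm(0)=(t_P,s_P-q)$ makes the angle $\pm\delta$ with $E_1$. We follow it over the interval $|t-t_P|\leq12\sqrt{V/\ep}$.

Let $l$ be its parameter and $\chi(l)$ the angle from $E_1$ to its direction. As long as the curve is in $\Omega$ and $|\chi|\leq\ep\ell$, equation (\ref{slope}) gives $0.9\le t'\le1.1$ and $|s'|\leq12\ep\ell$. Therefore
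$$
\chi'=-\varpi(\gamma')\in[-2\ep,-\ep/2],\qquad v'=\mu^{-1}\sin\chi .
$$
It follows that $|\chi|\leq C\sqrt V<\ep\ell$ and that, on both halves of the curve,
$$
\frac{dv}{d|l|}\leq2\,(\delta-\ep|l|/2)^+-\frac14\,(\ep|l|/2-\delta)^+ .
$$
Thus $v(0)-CV\leq v(l)\leq v(0)+V/8$. As $P\notin\mathcal K$ and $V$ is small, the curve cannot reach the axes. So it exists over the whole interval and stays in the interior of $\Omega'$. At its ends $|l|\geq10\sqrt{V/\ep}$, and so $v\leq v(0)-4V$. Together with (\ref{layer}), this shows that
\begin{equation}\label{exit}
\mbox{the ends of every $\gamma_q^\pm$, and the whole of $\gamma^\pm_{6V}$, lie in $\Omega_{v_*-V}$.}
\end{equation}

Let $E_\pm$, $b_\pm$, $g_\pm$ be the data of Lemma \ref{jacobi} for the two families. At $l=0$, $b_\pm$ is close to $-1$ and $|g_\pm|\leq2$. So $-2\leq b_\pm\leq-1/2$ and $|g_\pm|\leq3$ throughout. Hence the curves $\gamma^\pm_q$ are graphs over the $t$-interval which move down, as $q$ increases, with speed between $1/3$ and $3$. They foliate a compact region $N_\pm$. On it the parameter $q$ defines a function $q_\pm$, and
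\begin{equation}\label{q}
\la B\cdot,JE_\pm\ra=b_\pm\,dq_\pm,\qquad\nabla E_\pm=g_\pm\,dq_\pm\otimes JE_\pm .
\end{equation}

Consider a point of $N_+\cap N_-$ and the two leaves joining it to the line $t=t_P$. Along each leaf, the angle from $E_0$ to the direction changes by $-\int g\,ds$. The two leaves and a vertical segment of length at most $6V$ form a closed curve. The region between the two graphs has coordinate area at most $CV$, by (\ref{layer}). Since $g$ and $g_t$ are bounded, Green's formula shows that the angle from $E_-$ to $E_+$ is $2\delta+O(V)$. For small $V$ it is therefore positive, and
\begin{equation}\label{gap}
|\la JE_+,E_-\ra|\geq\delta/2\qquad\mbox{on }N_+\cap N_- .
\end{equation}
All crossings have the same sign, so a leaf of one family meets a leaf of the other at most once.

\medskip\noindent\textbf{3.} {\it A short separating curve.} The part of $\Omega'$ where $\rho>M(V)$ has $I$-area at most $CV$, by (\ref{areas}) and (\ref{layer}). By the coarea formula there is a regular value $R\in(M(V),M(V)+V^{1/4})$ of $\rho$, and of its restriction to $\Gamma_{v_*-V/4}$, whose level set in $\Omega'$ has $I$-length at most $CV^{3/4}$. This set consists of finitely many simple closed curves and cross-cuts of the disc $\Omega'$.

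A generic path from $P$ to $\Omega_{v_*-V}$ crosses the level set an odd number of times. So one component $\Lambda$ separates $P$ from $\Omega_{v_*-V}$. Let $G$ be the closure of the side of $\Lambda$ in $\Omega'$ which contains $P$. Since $\rho=R$ on $\Lambda$, inequality (\ref{dyadic}) will follow from
\begin{equation}\label{goal}
d(P,\Lambda)\leq CV^{1/4}.
\end{equation}

\noindent\textbf{4.} {\it Two paths to $\Lambda$.} Let $X\in(G\setminus\Lambda)\cap N_+\cap N_-$. By Lemma \ref{cone} and (\ref{q}), at each point of $N_\pm$ the conditions
$$
dq_\pm(Z)=1,\qquad|\la Z,E_\pm\ra|<C
$$
define a non-empty, open, convex subset of an affine line. A partition of unity gives smooth fields $Z_\pm$ on $N_\pm$ which satisfy them, and we can take $Z_+(X)$ and $Z_-(X)$ independent.

Let $\sigma_\pm$ be the trajectory of $Z_\pm$ from $X$. (These paths play the role of Efimov's chains.) It is a simple arc on which $q_\pm$ increases at unit rate. By (\ref{exit}) it meets $\Lambda$ before it can leave $N_\pm$, and we stop it the first time it does. On any subarc, $\int|\la\sigma'_\pm,E_\pm\ra|$ and $\int|\nabla_{\sigma_\pm'} E_\pm|$ are at most $C$ times the increment of $q_\pm$. There are two cases.

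(a) {\it The paths meet at a point other than $X$.} Let $X'$ be the first such point on $\sigma_+$, and put $H=(q_++q_-)(X')-(q_++q_-)(X)\in(0,12V]$. The two arcs from $X$ to $X'$ bound a disc $D$. They lie in the two bands $\{q_\pm(X)\leq q_\pm\leq q_\pm(X')\}$.

The complement of the union of these bands in the plane has no bounded component. Indeed, a point of the complement escapes along a vertical ray unless it lies between the bands. In that case it lies between two leaves of different families. These meet at most once, so the gap between them stays open up to one end of the $t$-interval.

Hence $D$ lies in the union of the bands, and $\int_DdA_*\leq CH$. In Lemma \ref{bigon} we thus have $m+\eta\leq CH\leq CV$ by (\ref{areas}), and $k\geq\delta/2$ by (\ref{gap}). For small $V$ the lemma applies and gives
\begin{equation}\label{a}
d(X,X')\leq C_1H/\delta,
\end{equation}
with $C_1$ independent of $X$, $P$ and $V$.

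(b) {\it The paths meet only at $X$.} Extend $\sigma_+$ along $\Lambda$ up to the end of $\sigma_-$, and extend $E_+$ by parallel transport. We obtain a Jordan curve in a layer $\{v_*-CV\leq v\leq v_*-V/4\}$. This layer is a disc, so it contains the disc bounded by the curve. Now $\eta\leq CV$, $m\leq CV^{3/4}$ and $k\geq\delta/2$, and Lemma \ref{bigon} gives
\begin{equation}\label{b}
d(X,\Lambda)\leq CV^{3/4}/\delta\leq CV^{1/4}.
\end{equation}

To finish, consider the set
$$
\{X\in G\cap N_+\cap N_-:\ d(P,X)\leq C_1(q_++q_-)(X)/\delta\}.
$$
It is compact and contains $P$. Choose $X$ in it with $q_++q_-$ maximal. Then $d(P,X)\leq C\sqrt V$. If $X\notin\Lambda$, case (a) is impossible, because (\ref{a}) would put $X'$ in the set. So either $X\in\Lambda$ or (\ref{b}) holds. This proves (\ref{goal}).
\end{proof}

\begin{theorem}\label{cont}
For an admissible pair, $L:U\Sigma\to(0,\infty]$ is continuous.
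\end{theorem}
\begin{proof}
Otherwise there are $w_n\to w$ and $0<\ell\leq\ell_0$ with $L(w_n)>L(w)+3\ell$. After flowing along $\xi_1$, we can assume that $L(w)<\ell/4$ and $L(w_n)>3\ell$. Choose $0<r\leq\ell^2/4$ so that the trajectories of $\xi_2+\lambda\xi_3$, $|\lambda|\leq1$, which start near $w$ exist for $|s|\leq r$.

Denote flows by $\phi$. For a small $s_0\in(0,r/8)$ put
$$
\Psi(t,s,\lambda)=\phi^{\xi_1}_t\circ\phi^{\xi_2}_{-s}\circ\phi^{\xi_2+\lambda\xi_3}_{s_0}(w).
$$
Then $\Psi(0,s_0,0)=w$. The partial derivatives at this point are $\xi_1$, $-\xi_2$ and $s_0(\xi_3+O(s_0))$, which are independent. So $w_n=\Psi(t_n,s_n,\lambda_n)$ for large $n$, with $(t_n,s_n,\lambda_n)\to(0,s_0,0)$.

The vector $w'=\phi^{\xi_1}_{-t_n}(w_n)$ has $L(w')>\ell$. By Proposition \ref{main}, $w''=\phi^{\xi_2}_{s_n}(w')$ has $L(w'')>\ell/2$. Since $w=\phi^{\xi_2+\lambda_n\xi_3}_{-s_0}(w'')$, a second application gives $L(w)>\ell/4$, a contradiction.
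\end{proof}

\begin{corollary}\label{proper}
If $w_n\to w$, $t_n\to t<\infty$, $0\le t_n<L(w_n)$, and the points $\gamma_{w_n}(t_n)$ stay in a compact set, then $t<L(w)$.
\end{corollary}
\begin{proof}
$L(w_n)-t_n$ has a positive lower bound, and $L(w_n)\to L(w)$.
\end{proof}

\section{An Efimov type theorem.}

We now use equations (\ref{T}). Along a $B$-geodesic with direction $E$ they give
\begin{equation}\label{clairaut}
\nu'=-\la E,T\ra,\qquad\la E,T\ra'=\nu,\qquad\la JE,T\ra'=0 .
\end{equation}

\begin{proposition}\label{finite}
Let $(I,B)$ be an admissible pair on a simply connected surface $\Sigma$. If some $T$ and $\nu$ satisfy (\ref{T}), then $\Sigma$ has finite area.
\end{proposition}
\begin{proof}
We distinguish two cases.

\medskip\noindent\textbf{1.} {\it $T$ vanishes at a point $o$.} Changing the sign of $(T,\nu)$ if necessary, $\nu(o)=1$. Along the $B$-geodesics from $o$ we have $\nu=\cos t$, $\la E,T\ra=\sin t$ and $\la JE,T\ra=0$. Differentiating the last identity with respect to the initial angle gives $b\cos t=g\sin t$. By Lemma \ref{jacobi}, $b$ and $g$ cannot vanish together, since $g(0)=1$. So $b\neq0$ for $0<t<\pi$, and
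$$W=\{\gamma_w(t):\ w\in U_o\Sigma,\ 0\le t<\min(\pi,L(w))\}$$
is open. By Corollary \ref{proper} it is also closed in $\{\nu\neq-1\}$.

The points where $\nu=-1$ are isolated, because $T=0$ and $\nabla T=-B$ there. Hence $\{\nu\neq-1\}$ is connected and equals $W$. By Lemma \ref{jacobi} its area is finite.

\medskip\noindent\textbf{2.} {\it $T$ has no zeros.} Then $\Sigma$ is a plane, and $Y=B^{-1}T$ is a field without zeros along which $\nu$ strictly decreases. By the Poincar\'e--Bendixson theory, a curve transverse to $Y$ meets each trajectory of $Y$ at most once. By (\ref{clairaut}), a $B$-geodesic runs along a trajectory of $Y$ if $\la JE,T\ra=0$, and is everywhere transverse to $Y$ otherwise. In particular every $B$-geodesic is injective.

We claim that $L$ is finite. Suppose that a $B$-geodesic $\gamma$ is defined on $[0,\infty)$. Then $\nu(\gamma(t))=A\cos(t-t_0)$ with $t_0>0$ and $0\leq A<1$, and $\la JE_\gamma,T\ra^2=1-A^2$. Choose $X$ slightly before $\gamma(t_0)$ on the trajectory of $Y$ through that point. Then $\nu(X)=\cos\theta>A$ for some $\theta\in(0,\pi/2)$.

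Let $\beta_\alpha$ be the $B$-geodesic from $X$ whose initial direction makes the angle $\alpha$ with $T$. By (\ref{clairaut}),
$$
\nu(\beta_\alpha(l))=\cos\theta\cos l-\sin\theta\cos\alpha\sin l,\qquad
|\la JE_\beta,T\ra|=\sin\theta\,|\sin\alpha| .
$$
Since $\sin\theta<\sqrt{1-A^2}$, wherever $\beta_\alpha$ meets $\gamma$ the vector $E_\beta$ is bounded away from $\pm E_\gamma$. Also $\beta_0(l_0)=\gamma(t_0)$ for a small $l_0>0$. The implicit function theorem continues this intersection to solutions of $\beta_\alpha(l(\alpha))=\gamma(t(\alpha))$, with
\begin{equation}\label{hit}
(l'+a)E_\beta+b\,JE_\beta=t'E_\gamma .
\end{equation}
As $b\neq0$ at $l_0$, we can choose the orientation so that $t'(0)>0$.

The value $l(\alpha)$ is never $0$ or $\pi$, since $|\nu(\beta_\alpha)|=\cos\theta>A$ at those times. So $0<l(\alpha)<\pi$, and then $l'$ and $t'$ are bounded, by (\ref{hit}) and Lemma \ref{jacobi}. For $0<\alpha<\pi$ the curve $\beta_\alpha$ is transverse to $Y$ and cannot return to the trajectory through $X$. Hence $t(\alpha)>t_0$. By Corollary \ref{proper}, the solution therefore extends to all of $[0,\pi]$.

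At $\alpha=\pi$ we have $\nu(\beta_\pi(l))=\cos(l-\theta)$, and this is less than $\cos\theta$ at $l=l(\pi)$. Thus $l(\pi)>\theta$, and $\nu(\beta_\pi(\theta))=1$. This is a zero of $T$, and the contradiction proves the claim.

Fix $o\in\Sigma$. By Theorem \ref{cont}, $L$ is bounded on $U_o\Sigma$. So $\exp_o$ has bounded domain, and it is a proper map by Corollary \ref{proper}. The only preimage of $o$ is the origin, which is a regular point. Hence $\exp_o$ has degree one modulo 2 and is onto. By Lemma \ref{jacobi}, $\Sigma$ has finite area.
\end{proof}

\begin{theorem}\label{efimov}
Let $M^2$ be a Riemannian surface with bounded Gaussian curvature. Then no complete surface immersed in $M^2\times\R$ has extrinsic curvature bounded above by a negative constant.
\end{theorem}
\begin{proof}
For such a surface $(I,S)$ is admissible, by (\ref{GC}). So $\Sigma$ has finite area, by Proposition \ref{finite}. At a critical point of $h$ the Hessian is $\pm S$, which is indefinite. Thus $h$ has no local extrema, and $\Sigma$ is a plane.

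Apply the coarea formula to a smooth proper function $\rho\geq0$ with $|\nabla\rho|\leq1$. It gives regular values $r_n\to\infty$ whose level sets have lengths $\ell_n\to0$. For large $n$, any two given points lie in a disc bounded by one component of $\{\rho=r_n\}$. On this disc $h$ attains its extrema at the boundary, so its oscillation is at most $\ell_n$. Hence $h$ is constant, which is impossible.
\end{proof}

By (\ref{GC}), $\det S\leq K$ in $\Sp^2\times\R$ and $\det S\leq K+1$ in $\Hy^2\times\R$. This gives the following.

\begin{corollary}\label{sharp}
Every complete surface in $\Sp^2\times\R$ has $\sup K\geq0$, and every complete surface in $\Hy^2\times\R$ has $\sup K\geq-1$.
\end{corollary}

Vertical cylinders and slices, respectively, show that both bounds are attained.

The hypothesis on $M^2$ in Theorem \ref{efimov} cannot be dropped (compare \cite{GT}). Give $\R^2$ the complete metric $dx^2+f(x)^2dy^2$ with $f'/f=4\cosh^2x$. Let $h'(x)=\tan\theta(x)$, where $2\sin^2\theta=1-\tanh x$. The entire graph of $h$ has extrinsic curvature $(\sin^2\theta)'f'/(2f)=-1$.

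The same method applies to other ambient spaces. Let $\mathbb E(\kappa,\tau)$ be the simply connected homogeneous 3-manifold which fibres, with bundle curvature $\tau$, over the surface of constant curvature $\kappa$. We allow $\kappa=4\tau^2$, so that $\Sp^3=\mathbb E(4,1)$. For compact surfaces and $\kappa\neq4\tau^2$, part (a) below is in \cite{TU}.

\begin{theorem}\label{other}
(a) Every complete surface in $\mathbb E(\kappa,\tau)$ has $\sup K\geq\min\{0,\kappa-4\tau^2\}$. In particular, $\sup K\geq0$ in $\Sp^3$.

(b) Every complete surface in $\Hy^3$ has $\sup K\geq-1$.
\end{theorem}
\begin{proof}
A counterexample is complete, simply connected and negatively curved, so its area is infinite. We show that it is finite.

(a) Put $B=S-\tau J$. By the compatibility equations in \cite{Da}, the tangent and normal parts of the unit vertical Killing field satisfy (\ref{T}), and
$$\det B=K-(\kappa-4\tau^2)\nu^2,\qquad|d^\nabla B|\leq|\kappa-4\tau^2|.$$
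So $(I,B)$ is admissible, and Proposition \ref{finite} applies.

(b) Here $B=S$ has $d^\nabla B=0$ and $\det B=K+1\leq-c$, so $(I,B)$ is admissible. The $B$-geodesics are the unit geodesics of $I\!I\!I$, whose curvature $K/(K+1)$ lies in $[1,1+1/c]$. In the rest of the proof, lengths refer to $I\!I\!I$. By Bonnet's theorem and Lemma \ref{jacobi}, it suffices to join any two points $o$, $X$ by a minimizing geodesic.

There is $\ell_1>0$ such that geodesics of length at most $\ell_1$ have no conjugate points. By the Gauss lemma and Corollary \ref{proper}, every path of length at most $\ell_1$ lifts through the exponential map at its initial point. Its ends are therefore joined by a geodesic which is not longer.

Let $R$ be the distance from $o$ to $X$. The usual Hopf--Rinow argument gives $w\in U_o\Sigma$ such that $\gamma_w(t)$ is at distance $R-t$ from $X$ whenever $t\le R$ and $t<L(w)$. Suppose that $L(w)\leq R$. Fix $t\in(0,L(w))$ with $L(w)-t<\ell_1$, and let $m=\min\{\ell_1,R-t\}$.

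Take a minimizing sequence of paths from $\gamma_w(t)$ to $X$. Replace their initial arcs of length $m$ by geodesics which are not longer, ending at points $X_n$. The lengths of these geodesics tend to $m$. Their initial directions tend to that of $\gamma_w$ at $t$, since a minimizing curve has no corner. Theorem \ref{cont} gives $L(w)-t\geq m$, so $m=R-t$ and $X_n\to X$. Corollary \ref{proper} now gives $L(w)-t>R-t$, a contradiction. Hence $L(w)>R$ and $\gamma_w(R)=X$.
\end{proof}

We do not know whether the bound in (a) is sharp when $\tau\neq0$ and $\kappa<4\tau^2$.

\section{Complete surfaces of constant curvature in $\Sp^2\times\R$.}

The Liebmann type theorem of \cite[Theorem 2]{AEG} states that, for each constant $K>1$, there is exactly one complete surface of curvature $K$ in $\Sp^2\times\R$ up to isometries, and that it is a rotational sphere. We can now deal with all the remaining values.

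\begin{theorem}
A complete surface of constant Gaussian curvature $K$ in $\Sp^2\times\R$ is a rotational sphere with $K>1$, a slice $\Sp^2\times\{t_0\}$ with $K=1$, or a vertical cylinder over a curve of $\Sp^2$ with $K=0$.
\end{theorem}
\begin{proof}
Corollary \ref{sharp} excludes $K<0$. If $K>0$, then $\Sigma$ is compact, and at a maximum of $h$ we have $K-1=\det S\geq0$. (That $0<K<1$ cannot occur is known; see \cite{TU}.) Two values remain.

\medskip\noindent\textbf{1.} $K=1$. We use a weighted form of the integral formula of \cite{TU}. Put $y=1-\nu^2=\det S$ and $W=(\operatorname{tr}S)T-ST$. From (\ref{GC}) and (\ref{T}),
$$
\operatorname{div}W=2\nu\det S-\nu|T|^2=\nu y,\qquad d\nu(W)=-|T|^2\det S=-y^2 .
$$
For $\ep>0$, the divergence theorem applied to $\nu\,(y+\ep)^{-1/2}W$ gives
$$
\int_\Sigma\frac{y^2}{(y+\ep)^{1/2}}\,dA=\int_\Sigma\frac{\ep\,\nu^2y}{(y+\ep)^{3/2}}\,dA\leq\sqrt\ep\,\area(\Sigma).
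$$
Letting $\ep\to0$ we get $y\equiv0$. So $h$ is constant and the surface is a slice.

\medskip\noindent\textbf{2.} $K=0$. Suppose that $U=\{\nu\neq0\}$ is not empty. On $U$ the form $A=I-dh^2$ is the pull-back of the metric of $\Sp^2$, so it is a metric of curvature $1$. By \cite[Lemma 1 and Theorem 1]{AEG}, $A$ and the second fundamental form are a Codazzi pair of extrinsic curvature $-1$. Their asymptotic lines therefore form a Chebyshev net. That is, on the universal cover of a component of $U$, the two $A$-unit asymptotic fields $X_1,X_2$ commute, and their $A$-angle $\omega\in(0,\pi)$ satisfies $X_1X_2\,\omega=-\sin\omega$.

Since $\det S=-\nu^2$, we have $SX_i=\pm\nu JX_i$. Moreover
$$\la JX_i,T\ra^2=|T|^2|X_i|^2-\la X_i,T\ra^2\leq A(X_i,X_i)=1 .$$
Hence $|d\nu(X_i)|\leq|\nu|$, by (\ref{T}). Also $|X_i|\leq1/|\nu|$, because $A\geq\nu^2I$. So in finite time a trajectory of $X_i$ can neither reach $\{\nu=0\}$ nor diverge in $\Sigma$, and both flows are complete.

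After reversing one variable, the flows give a solution of $\omega_{xy}=\sin\omega$ on all of $\R^2$ with $0<\omega<\pi$. No such solution exists; this is the analytic part of Hilbert's theorem \cite[Chapter 5]{Spi}. Thus $\nu\equiv0$. The vertical field is then tangent to the complete surface, which is a cylinder.
\end{proof}

\end{document}
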